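# Linear-Oracle Algorithms for Online Convex Optimization: Minimax Regret in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study online convex optimization with Lipschitz losses over a convex set in $\mathbf R^d$ which is accessible only through a Linear Optimization oracle. With one oracle call per round, the regret after $T$ rounds is known to be of order $T^{3/4}$ when the dimension is large enough, against $\sqrt T$ when projections are available. We show that, up to a logarithmic factor and for all $d$ and $T$, the minimax regret is $\sqrt T+\min[T^{3/4},d^{3/2}]$. Thus the price of avoiding projections is additive, and it is negligible until $d$ reaches about $T^{1/3}$. The upper bound is attained by a deterministic multi-stage algorithm with memory, and the lower bound holds for all randomized algorithms. We also determine the minimax regret for an arbitrary rate of oracle calls and, with one call per round, for strongly convex losses.

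## 1 Introduction

We consider the following sequential problem. In rounds $t=1,\dots,T$ a learner selects a point $x_t$ of a convex compact set $X\subset\mathbf R^d$ and then receives a convex loss $f_t$. The goal is to keep small the regret

$$\mathrm{Reg}_T=\sum_{t=1}^Tf_t(x_t)-\min_{u\in X}\sum_{t=1}^Tf_t(u).\tag{1}$$

If the diameter of $X$ and the Lipschitz constants of the losses are at most 1, projected gradient descent [19] ensures $\mathrm{Reg}_T\le\sqrt T$, which is the best possible order. On many domains, such as nuclear norm balls and combinatorial polytopes, projecting is much harder than maximizing a linear form. This motivates algorithms which access $X$ only through a Linear Optimization (LO) oracle.

The Online Frank–Wolfe algorithm of Hazan and Kale [8] makes one LO call per round and has regret $O(T^{3/4})$; see also [5]. Better rates are known for linear or smooth losses [11, 9], for polytopes and strongly convex sets [4, 17], and for other oracles [14]. Recently, Aggarwal [1], Sinha [16], and Weibel, Gaillard, Koolen and Taylor [18] proved that $T^{3/4}$ is optimal in general. With $b\ge1$ calls per round, the optimal dimension-free rate is $\sqrt T+T^{3/4}b^{-1/4}$ [1, 18].

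These lower bounds need a dimension which grows with $T$, and [16] lists the role of the dimension as an open question. It is shown in [1] that one call per round gives regret $O(\sqrt T)$ in dimensions two and three. For general $d$, one can compute a projection by cutting planes once in about $d$ rounds, which leads to regret about $\sqrt{dT}$. We know of no bound for general sets and nonsmooth losses better than $\min[T^{3/4},\sqrt{dT}]$.

In this paper we prove that with $b>0$ calls per round the minimax regret is, up to a logarithmic factor,

$$\Phi(d,T,b)=\sqrt T+\min\Big[T,\ \frac{T^{3/4}}{b^{1/4}},\ \frac{d^{3/2}}{b}\Big].\tag{2}$$

For instance, when $b=1$ and $d=T^{1/3}$, the bounds above give $T^{2/3}$, while the correct rate is $T^{1/2}$. As in [1, 16, 18], the resource we count is oracle calls, and computations between calls are unrestricted.

Our main contribution is the upper bound. Its algorithm resembles a scheme which Harchaoui, Juditsky and Nemirovski [6, Sections 3, 4] devised for norm minimization. There, an oracle answer is used twice: as a stored feasible point, and as a source of an affine bound which remains valid later. The work proceeds in stages. Within a stage a parameter is frozen until the answers certify a fixed amount of progress, and each stage contracts a product of two quantities. In our algorithm the frozen parameter is an ellipsoid, and the contracting product involves an integral over an outer approximation of $X$.

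Two other ingredients have precedents. Exponential weights on a shrinking outer approximation were used by Hazan, Hu, Li and Li [7], at the cost of $O(d\ln T)$ calls per round on average. That the best of several points can offset the second order term of a regret bound is known from learning with queried hints [2]. The new device is a multiscale routine (Section 4.1) which produces such an offset with logarithmically many calls per step. Our lower bound is a dimension-efficient variant of the construction in [1].

Section 2 specifies the model. Section 3 reduces regret minimization to a problem of building a convex hull, and Section 4 solves that problem. Section 5 gives the matching lower bound, and Section 6 treats strongly convex losses. The proofs are collected in the appendix.

## 2 Problem statement

We write $\|\cdot\|$ for the Euclidean norm, $B$ for its unit ball, and $h_C(\theta)=\max_{x\in C}\langle\theta,x\rangle$ for the support function of a compact set $C$. The symbols $O(1)$ and $c_0$ stand for positive absolute constants.

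**Linear Optimization oracle.** The learner knows $d,T$, a point $x_1\in X$, and a bound $D$ on the diameter of $X$. All other information on $X$ comes from an oracle which, given $\theta\in\mathbf R^d$, returns $x[\theta]\in\mathrm{Argmax}_{x\in X}\langle\theta,x\rangle$.

**Protocol.** The losses $f_t:\mathbf R^d\to\mathbf R$ are convex, and their subgradients at points of $X$ have norm at most a known $G$. In round $t$ the learner plays $x_t$, receives $f_t$, and then makes at most $\lfloor bt\rfloor-\lfloor b(t-1)\rfloor$ calls. Here the *rate* $b$ is a positive real. A possibly randomized learner is *admissible* if $x_t\in X$ almost surely, for every set, oracle and sequence of losses as above.

The minimax regret $\mathcal R(d,T,b)$ is the infimum, over admissible learners, of the worst-case expected regret, the set and the losses being fixed in advance. When proving upper bounds for this class we shift and scale so that $x_1=0$ and $G=D=1$. Then $0\in X\subset B$.

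**Log-concave distributions.** We use three known facts. For the first two see [13, Section 5].

**(F1)** For a log-concave density, a half-space with the mean on its boundary has probability at most $1-1/e$.

**(F2)** A nonzero linear form of a log-concave random vector is log-concave. A log-concave random variable $\zeta$ with mean 0 and variance 1 has density at most 1, and $\mathrm{Prob}\{|\zeta|>t\}\le e^{1-t}$. Consequently $\mathbf E|\zeta|^k\le e\,k!$, and $\mathbf Ee^{s\zeta}\le 1+2es^2\le e^{6s^2}$ for $|s|\le1/2$.

**(F3)** (Brascamp–Lieb [3].) A density proportional to $\exp\{\langle a,u\rangle-d\|u\|^2/2\}$ on a convex body has covariance $\preceq I/d$. Since this holds for every $a$, it bounds the Hessian of the logarithmic Laplace transform. Hence $\mathbf Ee^{\langle\theta,u-\mathbf Eu\rangle}\le e^{\|\theta\|^2/(2d)}$.

## 3 Gradient descent with memory

This section collects two simple tools, both obtained by standard arguments.

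### 3.1 The recurrence

We run gradient descent on the convex hull of the stored oracle answers. Projecting onto this hull requires no calls.

Split every round into $M=\max[1,\lfloor b\rfloor]$ substeps, and put $\gamma=1/(M\sqrt T)$ and $z_1=0$. Let $C_\tau$ be the convex hull of $0$ and all answers received before substep $\tau$. In round $t$ we play the point $x_t=z_{M(t-1)+1}$ and take $g_t\in\partial f_t(x_t)$. For each substep $\tau$ of the round we set

$$z_{\tau+1}=\mathrm{Proj}_{C_\tau}(z_\tau-\gamma g_t),\qquad \nu_\tau=\gamma^{-1}(z_\tau-\gamma g_t-z_{\tau+1}).\tag{3}$$

**Lemma 1.** *Whatever the queries, $x_t\in X$, $\|\nu_\tau\|\le1$, and*

$$\mathrm{Reg}_T\le\sqrt T+\frac1M\max_{u\in X}\sum_{\tau=1}^{MT}\big[\langle\nu_\tau,u\rangle-h_{C_\tau}(\nu_\tau)\big].$$

It remains to choose the queries, which leads to the following task.

**The hull building problem.** There are at most $N$ steps. Let $P_i$ be the convex hull of $0$ and the answers received before step $i$. At step $i$ we are given a vector $n_i\in B$, which may depend on the whole past, and then we make some calls. We want to keep small, for all $u\in X$, the *excess*

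$$\mathcal E(u)=\sum_i\big[\langle n_i,u\rangle-h_{P_i}(n_i)\big].\tag{4}$$

### 3.2 Locating a point

The second tool is the Center of Gravity method (see [15]), applied to the dual of the projection problem.

**Lemma 2.** *Let $Y\subset c+RB$ be a convex compact set given by an LO oracle, let $0<\epsilon\le R$, and let $L\ge3d\ln(2R/\epsilon)$ be an integer. One can make at most $L$ calls so that one of the queries $\theta$ satisfies*

$$\|\theta\|\le1,\qquad\langle\theta,c\rangle-h_Y(\theta)\ge\mathrm{dist}(c,P)-\epsilon,$$

*where $P$ is the convex hull of the answers.*

## 4 Multi-stage algorithm for hull building

Throughout this section $N\ge d+10$ and $J=\lfloor\log_2N\rfloor+1$.

### 4.1 The tracking routine

Let $W\subset RB$, $R\ge e$, be a convex compact set given by an LO oracle, and let $0<\epsilon\le1$. Call the answer $w$ to a query $q$ *short* if $\langle q,w\rangle<\|q\|$. A short answer certifies that $W$ does not contain $B$.

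The routine receives at most $N$ vectors $a_1,a_2,\dots$ of norm at most $\delta$, one per step. Put $A_0=0$ and $A_i=a_1+\dots+a_i$. Let $S_i$ be the convex hull of $\epsilon B$ and the answers which the routine received before step $i$, and let

$$Q_i=\{q:\langle q,w\rangle\le1\ \ \forall w\in S_i\}$$

be its polar. To *probe* a vector $y\ne0$ at step $i$ means to query the centroid of each of the two caps

$$Q_i^\pm(y)=\{q\in Q_i:\pm\langle q,y\rangle\ge\|y\|\},$$

skipping caps of zero volume. Probing $y=0$ means doing nothing.

For $0\le j\le J-2$ define $y_{j,0}=y_{j,1}=0$ and

$$y_{j,m}=A_{2^j(m-1)}-A_{2^{j+1}(\lfloor m/2\rfloor-1)},\qquad m\ge2.$$

This vector is a sum of at most $2^{j+1}$ of the $a_i$, and it is known at step $2^j(m-1)$. Step $i$ of the routine is as follows.

1. If $\|A_i\|>1/8$, stop.
2. Otherwise probe $a_i$ and the vectors $y_{j,\lfloor i/2^j\rfloor+1}$, $0\le j\le J-2$. If one of the answers is short, stop.

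A step uses at most $2J$ calls.

**Lemma 3.** *Let $\delta\le1/(100d)$ and $V=d\ln(R/\epsilon)$. For every step $t$, up to and including the one at which the routine stops,*

$$\sum_{i=1}^th_{S_i}(a_i)\ge\frac{\|A_t\|^2}{2J}-18\delta^2V^2.$$

The reason is that, in the absence of short answers, a vector of length about $k/d$ can be brought into the hull with about $k$ calls. Every exception is paid for by a drop in the volume of $Q_i$.

### 4.2 The stages

We set

$$\epsilon=\frac1N,\quad L=\lceil6d\ln N\rceil,\quad\beta=\frac{10^{-4}}J,\quad\delta=\frac\beta L,\quad\lambda=10\beta\delta\sqrt d.\tag{5}$$

The algorithm works with the set $Y=X+\epsilon B\subset2B$. An LO oracle for $Y$ is $\theta\mapsto x[\theta]+\epsilon\theta/\|\theta\|$, where the second term is omitted for $\theta=0$. Let $\bar P_i$ be the convex hull of $0$ and these modified answers received before step $i$. Let $\bar{\mathcal E}$ be the sum (4), taken over the steps made so far, with $\bar P_i$ in place of $P_i$. It is a known affine function of $u$.

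We maintain a convex compact set $U$ with $Y\subset U\subset2B$, starting from $U=2B$. At the beginning of a stage we form

$$Z=\int_U\exp\{\lambda\bar{\mathcal E}(u)-d\|u\|^2/2\}\,du.\tag{6}$$

Let $\pi$ be the probability distribution on $U$ with density proportional to the integrand, and let $c$ and $\Sigma$ be its mean and covariance. They are frozen for the duration of the stage, which has two parts.

**A. Locating the center.** During the first $L$ steps we apply Lemma 2 to $Y$ and $c$, with $R=4$, making one call per step. If after that the distance from $c$ to the current hull $\bar P$ exceeds $\epsilon$, the stage *ends with a cut* along the vector $\theta$ given by the lemma.

**B. Tracking.** Otherwise, from the next step on we run a fresh copy of the tracking routine with

$$W=10\Sigma^{-1/2}(Y-c),\qquad a_i=\delta\sqrt d\,\Sigma^{1/2}n_i.\tag{7}$$

A query $q$ to $W$ is executed as the query $\theta=\Sigma^{-1/2}q$ to $Y$. The stage ends when the routine stops. If it stops because of a short answer, the stage *ends with a cut* along the corresponding $\theta$.

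After a cut along $\theta$ we replace $U$ with $U\cap H$, where $H=\{u:\langle\theta,u\rangle\le h_Y(\theta)\}$. Otherwise $U$ is unchanged. The next stage starts at the next step.

**Proposition 1.** *The above algorithm makes at most $2J$ calls per step. After any number of steps not exceeding $N$,*

$$\max_{u\in X}\mathcal E(u)\le O(1)\,d^{3/2}\ln^4N.$$

The exponent $3/2$ arises as follows, logarithms aside. Tracking can keep up with a displacement of $1/d$ standard deviations of $\pi$ per step. These deviations are at most $d^{-1/2}$, so we can afford $\lambda\approx d^{-1/2}$. The stages keep $Z$ from growing, and this bounds the excess by about $d/\lambda$.

### 4.3 Efficiency estimate

To assemble the learner, take $N=\lceil bT\rceil+d+10$. Partition the substeps of (3) into consecutive groups of $K$ substeps, the last group possibly shorter. Here $K=2J$ if $b\ge1$, and $K=\lceil2J/b\rceil$ if $b<1$. In either case $2J$ calls can be made during a full group: for $b\ge1$ we make one after each substep.

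We run two separate copies of the hull building algorithm, one for the odd groups and one for the even groups. This is a standard way to absorb a delay [10, 1]. At the end of a group, its copy receives the vector $K^{-1}\sum\nu_\tau$, the sum being over the group. The calls which it requests are made during the next group.

**Theorem 1.** *For all $d,T\ge1$ and $b>0$, this deterministic learner is admissible. For every sequence of losses, even an adaptively chosen one, it ensures*

$$\mathrm{Reg}_T\le GD\Big[\sqrt T+O(1)\frac{d^{3/2}}b\ln^5N\Big].$$

The first term is the guarantee of projected gradient descent, with the same constant. The learner uses one subgradient per round and needs no assumption on the interior, curvature or facial structure of $X$. It does compute moments of explicitly given log-concave densities, and we make no claim about its arithmetic cost.

## 5 Lower complexity bound

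Following [1], we use a product with a simplex and reveal random information phase by phase. In [1] each phase has its own block of coordinates. Here a phase takes a single coordinate, and errors in all previously revealed coordinates are penalized as well. This keeps the dimension proportional to the number of phases.

Given positive integers $m,k,n$ and a real $\alpha>0$, let

$$X=[-\alpha,\alpha]^m\times\Big\{z\in\mathbf R^k_+:\sum_iz_i=1\Big\},\qquad\bar z=(1/k,\dots,1/k).$$

The point $x_1$ is a vertex, and the oracle returns the first maximizing vertex in a fixed order. Draw independent uniform signs $s_1,\dots,s_m$, and put

$$F_p(y,z)=\Big(\sum_{j\le p}(y_j-\alpha s_j)^2+\|z-\bar z\|^2\Big)^{1/2},\qquad1\le p\le m.$$

These functions are convex and 1-Lipschitz, and they vanish at $u_*=(\alpha s,\bar z)$. Split the first $T_0=mn$ rounds into $m$ phases of $n$ rounds, and let $p(t)$ be the phase of round $t$.

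**Lemma 4.** *Let $1+bT_0\le mk/72$. For $t\le T_0$ let $f_t=F_{p(t)}+\psi$, where $\psi$ is a convex function which does not depend on the signs. Then every admissible learner satisfies*

$$\mathbf E\sum_{t=1}^{T_0}F_{p(t)}(x_t)\ge\frac{T_0}{12}\min[\alpha,k^{-1/2}].$$

Together with Theorem 1, this determines the minimax regret.

**Theorem 2.** *For all $d,T\ge1$ and $b>0$, with $\Phi$ given by (2) and $N=\lceil bT\rceil+d+10$,*

$$c_0\,GD\,\Phi(d,T,b)\le\mathcal R(d,T,b)\le O(1)\,GD\,\Phi(d,T,b)\ln^5N.$$

For one call per round there are thus three regimes, up to logarithms:

| dimension | $d\le T^{1/3}$ | $T^{1/3}\le d\le T^{1/2}$ | $d\ge T^{1/2}$ |
|---|---|---|---|
| $\mathcal R/(GD)$ | $T^{1/2}$ | $d^{3/2}$ | $T^{3/4}$ |

Likewise, up to logarithms, the rate of calls which is necessary and sufficient for regret $O(GD\sqrt T)$ is $\min[T,d^{3/2}/\sqrt T]$.

## 6 Strongly convex losses

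For strongly convex losses, regret $O(T^{2/3})$ is achievable with $O(T)$ calls [12], and in fact with one call per round [17]. To our knowledge, the optimality of this rate has not been established. It follows from Lemma 4.

Fix $b=1$, $D=2$ and $G=3$. Let $\mathcal R_{\rm sc}(d,T)$ be the minimax regret when the losses are in addition strongly convex with modulus 1.

**Theorem 3.** *For all $d,T\ge1$,*

$$c_0\min[T^{2/3},d]\le\mathcal R_{\rm sc}(d,T)\le O(1)\min[T^{2/3},d\ln^2(2T)].$$

## 7 Appendix

### 7.1 Proofs for Section 3

**Proof of Lemma 1.** The sets $C_\tau\subset X$ increase, so $z_\tau\in C_\tau$. By the properties of the projection, $\|\nu_\tau\|\le1$, $\|z_{\tau+1}-z_\tau\|\le\gamma$ and $\langle\nu_\tau,z_{\tau+1}\rangle=h_{C_\tau}(\nu_\tau)$.

Let $u\in X$. Taking squared norms in the identity $z_\tau-u-\gamma g_t=z_{\tau+1}-u+\gamma\nu_\tau$, we get

$$\langle g_t,z_\tau-u\rangle\le\frac{\|z_\tau-u\|^2-\|z_{\tau+1}-u\|^2}{2\gamma}+\frac\gamma2+\langle\nu_\tau,u\rangle-h_{C_\tau}(\nu_\tau).$$

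The average of $\|x_t-z_\tau\|$ over the substeps of round $t$ is at most $\gamma(M-1)/2$. Summing over $\tau$ and dividing by $M$, we obtain

$$\sum_t\langle g_t,x_t-u\rangle\le\frac1{2\gamma M}+\frac{\gamma MT}2+\frac1M\sum_\tau[\langle\nu_\tau,u\rangle-h_{C_\tau}(\nu_\tau)].$$

The first two terms add up to $\sqrt T$, and $f_t(x_t)-f_t(u)\le\langle g_t,x_t-u\rangle$ by convexity. $\square$

**Proof of Lemma 2.** Let $\Theta_1=B$. At call $j$, query the centroid $\theta_j$ of $\Theta_j$, and let $v_j$ be the answer. If $v_j=c$, then $\theta_j$ is as required. Otherwise set

$$\Theta_{j+1}=\{\theta\in\Theta_j:\langle\theta-\theta_j,c-v_j\rangle\ge0\}.$$

The function $\phi(\theta)=\min_{j\le L}\langle\theta,c-v_j\rangle$ is concave, and $|\phi|\le R$ on $B$. Its maximum over $B$ is $\mathrm{dist}(c,P)$; let $\theta_*$ be a maximizer. By optimality of the answers,

$$\phi(\theta_j)=\langle\theta_j,c-v_j\rangle=\langle\theta_j,c\rangle-h_Y(\theta_j).$$

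Put $s=\epsilon/(2R)$. By (F1), $\mathrm{vol}\,\Theta_{L+1}<e^{-L/3}\mathrm{vol}\,B\le s^d\,\mathrm{vol}\,B$. Hence some $\theta\in(1-s)\theta_*+sB$ was removed at some call $j$. For this $j$,

$$\phi(\theta_j)>\langle\theta,c-v_j\rangle\ge\phi(\theta)\ge\phi(\theta_*)-2Rs=\mathrm{dist}(c,P)-\epsilon.\qquad\square$$

### 7.2 Proof of Lemma 3

Fix $t$. At all steps $i<t$ we have $\|A_i\|\le1/8$, and no answer is short. The sets $Q_i$ decrease, $Q_1=\epsilon^{-1}B$ and $Q_t\supset R^{-1}B$. Therefore

$$\ln(\mathrm{vol}\,Q_1/\mathrm{vol}\,Q_t)\le V.\tag{8}$$

**1⁰.** If $y\ne0$ is probed at a step $i<t$, then

$$\mathrm{vol}\,Q_{i+1}^\pm(y)\le(1-1/e)\,\mathrm{vol}\,Q_i^\pm(y).\tag{9}$$

Indeed, the centroid $\bar q$ of a cap has norm at least 1, so the answer $w$ satisfies $\langle\bar q,w\rangle\ge1$. Thus $Q_{i+1}\subset\{q:\langle q-\bar q,w\rangle\le0\}$, and (F1) applies.

**2⁰.** If $\|y\|\le1/4$ and $y\notin S_i$, then

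$$\mathrm{vol}\,Q_i\le e^{4d\|y\|}\big[\mathrm{vol}\,Q_i^-(y)+\mathrm{vol}\,Q_i^+(y)\big].\tag{10}$$

Indeed, by separation there is $q_0\in Q_i$ with $\langle q_0,y\rangle>1$. Let $s=2\|y\|\le1/2$. For $q\in Q_i\setminus Q_i^-(y)$,

$$\langle(1-s)q+sq_0,y\rangle\ge-\|y\|+s=\|y\|.$$

So the homothety with center $q_0$ and ratio $1-s$ maps $Q_i\setminus Q_i^-(y)$ into $Q_i^+(y)$. Since $(1-s)^{-d}\le e^{2sd}$, (10) follows.

**3⁰.** Consider the pairs $(j,m)$ with $m\ge2$ and $2^jm\le t$. For such a pair, $y=y_{j,m}$ satisfies $\|y\|\le\min[1/4,2^{j+1}\delta]$, and it is probed at each of the $2^j$ steps $2^j(m-1),\dots,2^jm-1$. Call the pair *failed* if $y\notin S_{2^jm}$.

For a failed pair, apply (10) at step $2^jm$ and then (9) at the $2^j$ preceding steps. The two caps are disjoint and $8d\delta\le0.08$, so

$$\mathrm{vol}\,Q_{2^jm}\le\big[e^{8d\delta}(1-1/e)\big]^{2^j}\mathrm{vol}\,Q_{2^j(m-1)}\le e^{-2^j/3}\,\mathrm{vol}\,Q_{2^j(m-1)}.$$

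For fixed $j$ these time intervals do not overlap. By (8), the number $N_j$ of failed pairs at level $j$ satisfies $2^jN_j\le3V$.

Similarly, call a step $i\le t$ *failed* if $a_i\notin S_i$. If $i<t$, then by (9) and (10) such a step removes at least the fraction $e^{-1-4d\delta}\ge1/3$ of the volume of $Q_i$. Hence there are at most $3V+1$ failed steps.

**4⁰.** Let $\tau_j(i)=2^j\max[\lfloor i/2^j\rfloor-1,0]$. Then $y_{j,\lfloor i/2^j\rfloor}=A_{\tau_j(i)}-A_{\tau_{j+1}(i)}$ and $\tau_0(i)=i-1$. Also $\tau_{J-1}(i)=0$, because $i\le N<2^J$. Consequently

$$A_i=a_i+\sum_{j=0}^{J-2}y_{j,\lfloor i/2^j\rfloor}.$$

Each of these $J$ terms belongs to $S_i$, unless it comes from a failed step or a failed pair. Since $0\in S_i$, the sum of the non-failed terms belongs to $JS_i$. Thus

$$Jh_{S_i}(a_i)\ge\langle a_i,A_i\rangle-\delta\rho_i,$$

where $\rho_i$ is the sum of the norms of the failed terms.

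A pair at level $j$ occurs for at most $2^j$ values of $i$. So level $j$ contributes to $\delta\sum_{i\le t}\rho_i$ at most

$$2\delta^24^jN_j\le2\delta^2(2^jN_j)^2\le18\delta^2V^2.$$

The failed steps contribute at most $(3V+1)\delta^2\le18\delta^2V^2$, as $V\ge1$. Finally,

$$\sum_{i\le t}\langle a_i,A_i\rangle=\frac12\|A_t\|^2+\frac12\sum_{i\le t}\|a_i\|^2\ge\frac12\|A_t\|^2.$$

Summing over $i\le t$ and dividing by $J$ completes the proof. $\square$

### 7.3 Proof of Proposition 1

**1⁰.** We first check that the lemmas apply. Lemma 2 does, since $L\ge3d\ln(8N)$. By (F3), $\Sigma\preceq I/d$, so $\|a_i\|\le\delta\le1/(100d)$. It remains to bound $W$.

We have $\epsilon B\subset U\subset2B$ and $\lambda\le1$. The logarithm of the density of $\pi$ is therefore Lipschitz on $U$ with constant $\lambda N+2d\le3N$. Fix a unit vector $v$ and let $s=1/(20N)$. The maps $T_\pm u=(1-s)u\pm s\epsilon v$ send $U$ into itself and move points by at most $3s$. A change of variables gives, for every function $\varphi\ge0$,

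$$\mathbf E_\pi\varphi(u)\ge(1-s)^de^{-9Ns}\,\mathbf E_\pi\varphi(T_\pm u)\ge\tfrac12\mathbf E_\pi\varphi(T_\pm u).$$

Take $\varphi(u)=\langle v,u-c\rangle^2$ and average over the two signs. This yields $v^T\Sigma v\ge s^2\epsilon^2/2=1/(800N^4)$. Hence $W\subset1160N^2B\subset N^5B$, as $N\ge11$. So Lemma 3 applies with $R=N^5$ and $V=6d\ln N$, and then $\delta V\le\beta$.

**2⁰.** Consider a stage, with set of steps $\mathcal I$. Primes will mark the values of quantities at its end. Let $H$ be the half-space of the cut, or $\mathbf R^d$ if there is no cut. Define

$$\xi(u)=\lambda\sum_{i\in\mathcal I}\langle n_i,u-c\rangle,\qquad\Gamma=\lambda\sum_{i\in\mathcal I}[h_{\bar P_i}(n_i)-\langle n_i,c\rangle],\qquad\kappa=-\ln\mathbf E_\pi[1_He^\xi].$$

By (6),

$$\ln Z'=\ln Z-\kappa-\Gamma.\tag{11}$$

Let $w(u)=10\Sigma^{-1/2}(u-c)$, and define $a_i$ by (7) for all $i\in\mathcal I$. By (5),

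$$\lambda\langle n_i,u-c\rangle=\beta\langle a_i,w(u)\rangle.\tag{12}$$

The stopping rule gives $\|\sum_{i\in\mathcal I}a_i\|\le L\delta+1/8+\delta\le1/5$. So under $\pi$ the variable $\xi$ has mean 0 and standard deviation at most $2\beta$. By (F2),

$$\kappa\ge-24\beta^2,\qquad\mathbf E_\pi e^{2\xi}\le e^{96\beta^2}.\tag{13}$$

Suppose the stage ends with a cut along $\theta$. Then $\theta\ne0$ and

$$h_Y(\theta)\le\langle\theta,c\rangle+\|\Sigma^{1/2}\theta\|/10.$$

In part A this follows from Lemma 2, which even gives $h_Y(\theta)<\langle\theta,c\rangle$. In part B it follows from the definition of a short answer. By (F1) and (F2), $\pi(H)\le1-1/e+1/10<3/4$. The Cauchy–Schwarz inequality and (13) now give

$$\kappa\ge\tfrac12\ln\tfrac43-48\beta^2\ge\tfrac18\quad\text{for a stage ending with a cut.}\tag{14}$$

**3⁰.** Next we bound $\Gamma$ from below. Let $r=\sqrt d\,\mathrm{dist}(c,\bar P)$, where $\bar P$ is the hull at the beginning of the stage. Each step of part A contributes at least $-\lambda r/\sqrt d$. So part A contributes at least $-L\lambda r/\sqrt d=-10\beta^2r$.

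During part B, $\mathrm{dist}(c,\bar P_i)\le\epsilon$ and $w^{-1}(\epsilon B)\subset c+\epsilon B$. The current hull $S_i$ of the tracking routine therefore satisfies $w^{-1}(S_i)\subset\bar P_i+2\epsilon B$. By (12), step $i$ contributes at least $\beta h_{S_i}(a_i)-2\lambda\epsilon$.

Let $A$ be the sum of the $a_i$ over part B, with $A=0$ if this part is empty. By Lemma 3 and $18\beta^3\le\beta^2$,

$$\Gamma\ge-10\beta^2r+\frac{\beta\|A\|^2}{2J}-\beta^2-2\lambda\epsilon|\mathcal I|.\tag{15}$$

**4⁰.** We claim that for a completed stage

$$r'\le2\kappa+4.\tag{16}$$

The new distribution $\pi'$ has density $e^\kappa1_He^\xi$ with respect to $\pi$. Let $\|\zeta\|=\sqrt d$. By the Jensen and Cauchy–Schwarz inequalities, (13) and (F3),

$$\langle\zeta,c'-c\rangle\le\ln\mathbf E_{\pi'}e^{\langle\zeta,u-c\rangle}\le\kappa+\tfrac12\ln\mathbf E_\pi e^{2\xi}+\tfrac12\ln\mathbf E_\pi e^{2\langle\zeta,u-c\rangle}\le\kappa+48\beta^2+1.$$

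Thus $\sqrt d\,\|c'-c\|\le\kappa+3/2$.

Moreover, $\mathrm{dist}(c,\bar P')\le\|c'-c\|+\epsilon$. This is clear if part B was entered. Otherwise the stage ended with a cut in part A, and since $c'\in H$, Lemma 2 gives

$$\|c-c'\|\ge\langle\theta,c-c'\rangle\ge\langle\theta,c\rangle-h_Y(\theta)\ge\mathrm{dist}(c,\bar P')-\epsilon.$$

Hence $r'=\sqrt d\,\mathrm{dist}(c',\bar P')\le2\sqrt d\,\|c'-c\|+\sqrt d\,\epsilon$, and (16) follows.

**5⁰.** Consider the logarithm $\Psi=\ln Z+10\beta^2r$ of the product $Ze^{10\beta^2r}$. For a completed stage, (11), (15) and (16) imply

$$\Psi'-\Psi-2\lambda\epsilon|\mathcal I|\le-(1-20\beta^2)\kappa+41\beta^2-\frac{\beta\|A\|^2}{2J}.$$

If the stage ends with a cut, the right hand side is negative by (14). Otherwise $\|A\|>1/8$, and by (13) and (5) the right hand side is at most

$$65\beta^2-\frac{\beta}{128J}=\Big(65-\frac{10^4}{128}\Big)\beta^2<0.$$

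For an unfinished last stage, (11), (13) and (15) give $\ln Z'\le\Psi+25\beta^2+2\lambda\epsilon|\mathcal I|$.

At the first stage $c=0$ by symmetry, so $r=0$ and $\Psi\le\ln\mathrm{vol}(2B)$. Summing over the stages and using $\epsilon N=1$ and $\lambda\le1$, we find that the final value of $Z$ satisfies

$$\ln Z\le\ln\mathrm{vol}(2B)+3.$$

**6⁰.** Let $u\in X$. Then $u+\epsilon B\subset Y\subset U\subset 2B$. Since $\bar{\mathcal E}$ is affine, Jensen's inequality on this ball gives

$$\ln Z\ge\ln\mathrm{vol}(\epsilon B)+\lambda\bar{\mathcal E}(u)-2d.$$

Therefore $\lambda\bar{\mathcal E}(u)\le d\ln(2N)+2d+3$. By (5), $1/\lambda=L/(10\beta^2\sqrt d)\le O(1)\sqrt d\,\ln^3N$. Finally, $\bar P_i\subset P_i+\epsilon B$, whence $\mathcal E(u)\le\bar{\mathcal E}(u)+1$. $\square$

### 7.4 Proof of Theorem 1

There are at most $\lceil MT/K\rceil\le N$ groups, and the vectors passed to the two copies belong to $B$. Consider the group which produces the $i$-th vector $n_i$ of one of the copies. All earlier calls of this copy are completed before the group starts, so $C_\tau\supset P_i$ throughout the group. By sublinearity of $h_{P_i}$,

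$$\sum_{\tau\text{ in the group}}[\langle\nu_\tau,u\rangle-h_{C_\tau}(\nu_\tau)]\le K\,[\langle n_i,u\rangle-h_{P_i}(n_i)].$$

Lemma 1 and Proposition 1, applied to both copies, give

$$\mathrm{Reg}_T\le\sqrt T+O(1)(K/M)\,d^{3/2}\ln^4N.$$

It remains to note that $K/M\le4J/b$. $\square$

### 7.5 Proofs for Section 5

**Proof of Lemma 4.**

**1⁰.** Almost surely, $x_t$ lies in the convex hull of $x_1$ and the answers received before it is played. We recall the argument of [1, Lemma 4.6].

Fix the signs and a set $\mathcal V\ni x_1$ of vertices. Equip $\mathrm{Conv}\,\mathcal V$ with the oracle which returns the first maximizer in $\mathcal V$. As long as the answers for $X$ belong to $\mathcal V$, the runs on $X$ and on $\mathrm{Conv}\,\mathcal V$ with the same random seed coincide. By admissibility, the event that all these answers belong to $\mathcal V$ while $x_t\notin\mathrm{Conv}\,\mathcal V$ has probability zero. There are finitely many choices of the signs and of $\mathcal V$, so the claim follows.

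**2⁰.** Call $x_1$ and the answers received in the first $T_0$ rounds *atoms*. An unused call is treated as returning $x_1$. Then there are at most $1+bT_0$ atoms, and each has a deterministic phase of arrival $a$, with $a=0$ for the initial point.

Write an atom as $(\alpha\sigma,e_i)$, where $\sigma\in\{\pm1\}^m$. It is independent of $s_{a+1},\dots,s_m$. Call it *good for phase* $p\ge a$ if $\sigma_j\ne s_j$ for at most $(p-a)/4$ indices $j\in(a,p]$. By Hoeffding's inequality this has probability at most $e^{-(p-a)/8}$, and these bounds sum over $p$ to less than 9.

The expected number of good pairs (atom, phase) is thus at most $9(1+bT_0)\le mk/8$. Consequently, the expected number of phases with at most $k/4$ good atoms is at least $m/2$.

**3⁰.** Let $p$ be such a phase, and let $x_t=(y,z)$ be played in it. Write $x_t$ as a convex combination of atoms with $a\le p$.

Suppose first that the good atoms have total weight at least $1/2$. Let $I$ be the set of their simplex indices, so that $|I|\le k/4$. Then $\sum_{i\in I}(z_i-1/k)\ge1/4$, whence $\|z-\bar z\|\ge1/(2\sqrt k)$.

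Otherwise consider the affine function

$$\ell(y)=\sum_{j\le p}\frac{\alpha-s_jy_j}{p-j+1},$$

all of whose terms are nonnegative on $X$. At an atom which is not good, more than $(p-a)/4$ terms are at least $2\alpha/(p-a)$, so $\ell\ge\alpha/2$. Hence $\ell\ge\alpha/4$ at $x_t$. Since $\sum_{j\ge1}j^{-2}<9/4$, the Cauchy–Schwarz inequality gives $F_p(x_t)\ge\alpha/6$.

In both cases $F_p(x_t)\ge\min[\alpha,k^{-1/2}]/6$. Together with 2⁰ this proves the lemma. $\square$

**Proof of Theorem 2.** By scaling, the particular values of $G$ and $D$ are immaterial.

**1⁰.** For the upper bound we treat the three terms of the minimum in (2). The first is trivial, and the third is Theorem 1. For the second we use the following result of [18]: with an integer number $b$ of calls per round, regret $4.8\,GD\max[\sqrt T,T^{3/4}b^{-1/4}]$ is achievable. Rounding $b$ down covers all $b\ge1$.

For $1/T\le b<1$, keep the action constant between consecutive calls and apply this result, with one call per block, to the summed subgradients. There are at most $2bT$ blocks, each of at most $2/b$ rounds. The regret is then at most $O(1)GD\,b^{-1}(bT)^{3/4}$. For $b<1/T$ the first term is smaller than the second.

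**2⁰.** For the lower bound, two estimates hold already on a segment with endpoint $x_1$. Linear losses with independent random signs give the classical bound $c_0GD\sqrt T$. Further, an admissible learner must play $x_1$ until its first call, since $X$ might be $\{x_1\}$. A fixed linear loss therefore gives the bound $GD\min[T,1/b]$.

Put $Q=\min[bT,d^2/1000]$. If $Q<1$, then $T<1/b$ or $d<32$, and these two estimates suffice.

**3⁰.** Let $Q\ge1$. It is enough to prove the bound $c_0GD\,Q^{3/4}/b$. Take

$$m=k=\lceil12\sqrt Q\rceil\le13\sqrt Q,\qquad\alpha=m^{-1/2},\qquad n=\lfloor Q/(bm)\rfloor.$$

If $n=0$, then $\sqrt Q/b<13$. Hence $(Q^{3/4}/b)^2\le13Q/b\le13T$, and the classical bound suffices.

If $n\ge1$, then $Q/(2b)\le T_0\le Q/b\le T$. Also $m+k\le d$ and $1+bT_0\le2Q\le mk/72$. Use the losses $F_{p(t)}$ for $t\le T_0$ and zero losses afterwards, so that we may take $G=1$ and $D=3$. The point $u_*$ has zero loss. By Lemma 4, the expected regret is at least $T_0/(12\sqrt m)\ge c_0Q^{3/4}/b$ on average over the signs, and hence for some fixed choice of the signs. $\square$

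### 7.6 Proof of Theorem 3

**1⁰.** For the lower bound, let $m=\lfloor\min[T^{1/3},\sqrt{d/2}]\rfloor$. If $m<12$, a constant bound suffices. It is provided by $X=[0,e_1]$, $x_1=0$ and $f_t(x)=\|x-e_1\|^2/2$.

If $m\ge12$, take $k=m^2$, $\alpha=1/(12m)$ and $n=\lfloor m^2/144\rfloor$. Then $m+k\le d$, $T_0\le T$ and $1+T_0\le mk/72$. Use the losses

$$f_t(x)=F_{p(t)}(x)+\tfrac12\|x-(0,\bar z)\|^2\quad(t\le T_0),\qquad f_t(x)=\tfrac12\|x-u_*\|^2\quad(t>T_0).$$

They are strongly convex with modulus 1, and the instance satisfies $D\le2$ and $G\le3$. The point $u_*$ pays $m\alpha^2/2=\alpha/24$ in each of the first $T_0$ rounds and nothing later. By Lemma 4, the expected regret is at least

$$T_0\Big(\frac\alpha{12}-\frac\alpha{24}\Big)=\frac n{288}\ge c_0\min[T^{2/3},d].$$

**2⁰.** The upper bound $O(1)T^{2/3}$ is the result of [17] quoted in Section 6. For the other bound we follow the leader with a delay. Let $x_1=0$ and

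$$\phi_t(x)=\langle g_t,x\rangle+\tfrac12\|x-x_t\|^2,\qquad c_t=\frac1t\sum_{s\le t}(x_s-g_s),\qquad u_t=\mathrm{Proj}_X(c_t).$$

By strong convexity, $f_t(x_t)-f_t(u)\le\phi_t(x_t)-\phi_t(u)$. The point $u_t$ minimizes $\sum_{s\le t}\phi_s$ over $X$, so by induction $\sum_t\phi_t(u_t)\le\sum_t\phi_t(u)$ for all $u\in X$. As $\phi_t$ is 5-Lipschitz on $X$,

$$\mathrm{Reg}_T\le5\sum_t\|x_t-u_t\|.$$

Since $\|x_s-g_s\|\le5$, we also have $\|u_t-u_s\|\le\|c_t-c_s\|\le10(t-s)/t$ for $s\le t$.

Let $L=\lceil3d\ln(14T^2)\rceil$, and play $x_1$ in the first $2L$ rounds. For $s=L,2L,\dots$, use the calls of rounds $s+1,\dots,s+L$ to apply Lemma 2 to $X$ and $c_s$, with $R=7$ and $\epsilon=T^{-2}$. In the following $L$ rounds play the projection $\hat x$ of $c_s$ onto the convex hull of these answers.

For $\|\theta\|\le1$ we have $\langle\theta,c_s\rangle-h_X(\theta)\le\|u_s-c_s\|$. So Lemma 2 gives $\|\hat x-c_s\|\le\|u_s-c_s\|+\epsilon$, whence

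$$\|\hat x-u_s\|^2\le\|\hat x-c_s\|^2-\|u_s-c_s\|^2\le14\epsilon.$$

Thus $\|x_t-u_t\|\le4/T+20L/t$ for $t>2L$, and this bound is trivial for $t\le2L$. Summing over $t$, we obtain $\mathrm{Reg}_T\le O(1)\,d\ln^2(2T)$. $\square$
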